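\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\ind}{ind}

\title{Remote Points and Cell-Probe Lower Bounds:\\ Removing the Logarithm and Sharpening the Word-Size Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guruswami, Lyu and Yuan showed that an $O(r\log n)$-wise independent string is certifiably $(\frac12-\eps)$-far from the range of any $m$ depth-$t$ decision trees over $n$ cells of $w$ bits, once $m\ge 2^{O(tw)}\eps^{-4}r(n/r)^{t/2}\log n$. We strengthen this theorem in two ways.

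First, for fixed $t,w,\eps$ we remove the factor $\log n$. This gives strong refutation of semi-random $t$-XOR at the density of the hypergraph Moore bound, for every arity and every level $r$. Second, keeping the logarithm, we replace $2^{O(tw)}\eps^{-4}$ by $2^{tw/2}\eps^{-2}$ for even $t$ and by $w2^{(t+1)w/2}\eps^{-2}$ for odd $t$. A matching construction shows that the exponent of $\eps$ is optimal, and that the exponent of $2^w$ is optimal for even $t$.

As applications, we determine the cell-probe space complexity of $k$-wise independent bits to within one logarithm for every even query time, and we solve $\mathsf{NC}^0_3$ range avoidance at linear stretch in polynomial time.
\end{abstract}

\section{Introduction}

Korten, Pitassi and Impagliazzo \cite{KPI25} discovered that refuting CSPs with pseudorandom right-hand sides yields static data structure lower bounds and range avoidance algorithms. Guruswami, Lyu and Yuan \cite{GLY25} extended their results to odd locality, by reducing to the semi-random XOR refutation of \cite{GKM22,HKM23}. The resulting bound has three losses: a factor $\log n$, a large power of the alphabet size, and a factor $\eps^{-2}$ at odd locality. This paper addresses all three.

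\medskip\noindent\textbf{Roadmap of Introduction.} Section~\ref{sec:main} states the main theorem and compares it with earlier work. Sections~\ref{sec:ds} and~\ref{sec:avoid} give its applications, and Section~\ref{sec:tech} describes the ideas of the proof.

\subsection{Certifying Remote Points}\label{sec:main}

\paragraph*{Notation.} Logarithms are binary, and implicit constants depend only on $t$. The alphabet $\Sigma$ has size $q=2^w\ge2$. A \emph{$t$-query circuit} is a map $C:\Sigma^n\to\{\pm1\}^m$ whose outputs are given as adaptive decision trees of depth at most $t$. Relative Hamming distance is denoted by $\Delta$. We set $\kappa=1$ if $t$ is even and $\kappa=w\sqrt q$ if $t$ is odd.

For $\alpha\subseteq[m]$ write $b^\alpha=\prod_{i\in\alpha}b_i$. A distribution on $\{\pm1\}^m$ is \emph{$(k,\eta)$-biased} if $|\E\, b^\alpha|\le\eta$ whenever $1\le|\alpha|\le k$. This includes $k$-wise independence ($\eta=0$) and almost $k$-wise independence. An algorithm \emph{certifies} a statement if it accepts, and it is required never to accept when the statement is false.

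\begin{theorem}[Main]\label{thm:main}
For every $t\ge2$ there is a constant $c$ with the following property. Let $t\le r\le n/2$, $\eps\in(0,\frac12]$ and $k=\lceil c\,r\log(qn/r)\rceil$. Let $C:\Sigma^n\to\{\pm1\}^m$ be a $t$-query circuit, and let $\cD$ be $(k,\eta)$-biased. Assume that either
\begin{align*}
\textup{(a)}\quad& m\ge c\,q^{7t}\,\eps^{-6}\cdot r\,(n/r)^{t/2} &&\text{and}\quad \eta\le(\eps/q)^k,\quad\text{or}\\
\textup{(b)}\quad& m\ge c\,\kappa\,\eps^{-2}\cdot k\,(qn/r)^{t/2} &&\text{and}\quad \eta\le m^{-k}.
\end{align*}
Then, with probability at least $1-n^{-2}$ over $b\sim\cD$, a deterministic algorithm given $C$ and $b$ certifies that
\[ \min_{x\in\Sigma^n}\Delta(C(x),b)\ge\tfrac12-\eps . \]
It runs in time $\mathrm{poly}(m)(q/\eps)^{O(k)}$ in case \textup{(a)} and $\mathrm{poly}(m)2^{O(k)}$ in case \textup{(b)}.
\end{theorem}

\paragraph*{Discussion.} In this notation, the main theorem of \cite{GLY25} requires
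\[ m\ge q^{O(t)}\eps^{-4}\cdot r(n/r)^{t/2}\log n . \]
Its proof gives the power $q^{4t}$ for even $t$ and $q^{8t}$ for odd $t$.\footnote{That theorem is stated with running time $\mathrm{poly}(m,n^{O(t)})$ and a milder condition on $\eta$. Its proof invokes an XOR refutation theorem which takes time $n^{O(r)}$ and needs $\eta\le(\eps/q^t)^{\Theta(k)}$. We compare with these.}

For fixed $t,q,\eps$, part (a) deletes the factor $\log n$ and keeps the running time $n^{O(r)}$. To our knowledge this is new even for XOR with uniform $b$, apart from even $t$ and constant $r$, where Grothendieck's inequality suffices. Two recent results are closest to it.
\begin{itemize}
\item Bandeira et al.\ \cite{BKNPW26} and Schmidhuber and Hastings \cite{SH26a} proved Feige's conjectured hypergraph Moore bound: $O(r(n/r)^{t/2})$ hyperedges force an even cover of size $O(r\log n)$. Packing such covers certifies only distance $\Omega(1/(r\log n))$. Part (a) certifies distance $\frac12-\eps$ at the same density. It also implies the Moore bound, since parities with no short even cover are $k$-wise independent on a uniform input.
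\item Schmidhuber and Hastings \cite{SH26b} strongly refute $t$-XOR with $O(\eps^{-2}r(n/r)^{t/2})$ constraints when the hypergraph is \emph{random}, the signs are uniform, and $r\log n\le n^{1-\Omega(1)}$. Part (a) allows every hypergraph, pseudorandom signs and every $r\le n/2$, with a worse dependence on $\eps$.
\end{itemize}

Part (b) saves a polynomial factor when $w=\Theta(\log n)$. For odd $t$ it also improves the $\eps^{-4}$ of \cite{HKM23,GLY25} to $\eps^{-2}$, already for Boolean XOR. The closest large-alphabet result is that of Kocurek and Manohar \cite{KM25}, who obtain the analogous dependence on the field size for sparse \emph{linear} equations with uniform field-valued right-hand sides. Part (b) covers arbitrary adaptive trees. The next theorem shows that, for even $t$, it is optimal up to a factor $O(\log(qn/r))^{t/2}$.

\begin{theorem}\label{thm:tight}
Let $t,k\ge2$ and $n\ge tkq$. There is a non-adaptive $t$-query circuit on $\Sigma^n$ with $m_0=\Omega(k(qn/k)^{t/2})$ outputs that are $k$-wise independent on a uniform input. For every $\eps\in(0,\frac12]$ there are also a $t$-query circuit $C$ with $\Omega(m_0/\eps^2)$ outputs and a $k$-wise independent $\cD$ such that $\E_{b\sim\cD}\min_x\Delta(C(x),b)\le\frac12-\eps$.
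\end{theorem}

Two gaps remain. We do not obtain the savings of (a) and (b) simultaneously, and we do not know whether the factor $\kappa$ is needed for odd $t$.

\subsection{Data Structure Lower Bounds}\label{sec:ds}

A static problem is a matrix $f$ with entries $\pm1$ and $m$ columns. A cell-probe data structure stores any given row in $S$ cells of $w$ bits, and recovers any entry of that row with $t$ adaptive probes.

\begin{theorem}\label{thm:ds}
Fix $t\ge2$. Let $q\le m$ and $c'\log m\le k\le m$, for a large enough constant $c'$. If the rows of $f$ support a $(k,\eta)$-biased distribution, then every $t$-probe data structure for $f$ satisfies
\[
S=\Omega\Bigl(\frac{m^{2/t}k^{1-2/t}}{\kappa^{2/t}\,q\log m}\Bigr)\ \text{ if }\eta\le m^{-k},\qquad
S=\Omega\Bigl(\frac{m^{2/t}(k/\log m)^{1-2/t}}{q^{14}}\Bigr)\ \text{ if }\eta\le(4q)^{-k}.
\]
\end{theorem}

The previous bound was $m^{2/t}k^{1-2/t}/(q^{O(1)}\log m)$ \cite{KPI25,GLY25}. For constant $q$, the second inequality gains a factor $(\log m)^{2/t}$. For even $t$, Theorem~\ref{thm:tight} matches the first inequality to within $O(\log m)$ for all $q\le(m/k)^{1/t}$. At the end of that range it meets Siegel's bound $\widetilde\Omega(k(m/k)^{1/t})$ \cite{Sie04}.

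\subsection{Range Avoidance}\label{sec:avoid}

In $\mathsf{NC}^0_t$-Avoid we are given a Boolean circuit whose outputs each read $t$ input bits, and we must find a string outside its range. The best polynomial-time algorithm we know of needs $m=\Omega(n^{(t-1)/2}\log n)$ \cite{GLY25}.

\begin{theorem}\label{thm:avoid}
For every $t\ge3$ there is a constant $c$ such that $\mathsf{NC}^0_t$-Avoid is solvable in deterministic polynomial time when $m\ge c\,n^{(t-1)/2}$. In particular, linear stretch suffices for $t=3$.
\end{theorem}

\subsection{Our techniques}\label{sec:tech}

\paragraph*{Reweighting by a matrix.} Splitting a tree into parities wastes a large power of $q$. For part (b) we therefore keep one Kikuchi matrix \cite{WEM19} $A_i$ per tree. The degree reweighting of \cite{HKM23} cannot control these matrices, because all leaves of a tree share one random sign. We reweight by the non-diagonal matrix $\sum_iA_i^2$, in the spirit of the noncommutative Khintchine inequality \cite{LP91}. The variance then matters only on the vectors that encode inputs, where it is small.

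\paragraph*{A spectral split for odd arity.} As in \cite{GKM22,HKM23}, we group the outputs by their first query and apply Cauchy--Schwarz. Those works decompose the hypergraph and delete Kikuchi edges. We instead split each group along the spectrum of its own variance matrix, and bound the two parts separately. Both (a) and (b) use this split.

\paragraph*{Removing dense windows.} For part (a) we use the parity lift of the Kikuchi graph and its orientation by ``windows.'' Both are due to Schmidhuber and Hastings \cite{SH26a}, who use high girth to ensure that no window contains many hyperedges. Our hypergraph is arbitrary, so we remove dense windows and refute them by exhaustive search. There are too many candidate windows to enumerate. We show that it suffices to inspect those met by a truncated random walk, a device borrowed from local graph clustering \cite{ST13}.

\section{Reductions and Kikuchi Matrices}

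Put $\Phi_b(x)=\sum_ib_iC(x)_i$. Our goal is to certify that $\Phi_b(x)\le2\eps m$ for all $x$. By padding, we may assume that every path of every tree reads exactly $t$ distinct cells. Let $h=\lfloor t/2\rfloor$.

\subsection{From Trees to XOR}\label{sec:xor}

We use a variant of the layering reduction of \cite{GLY25}. Fix $a\in\Sigma^t$. When tree $i$ receives the answers $a$, it reads cells $u_{i1},\dots,u_{it}$ and outputs a sign $o_i$. Define the $t$-XOR instance $\psi_a(y)=\sum_ib_io_i\prod_{j}y_{j,u_{ij}}$ on $tn$ variables.

We have $\Phi_b(x)=\sum_a\psi_a(y^{a,x})$, where $y^{a,x}_{j,u}=\mathbf 1\{x_u=a_j\}$. Since $\psi_a$ is multilinear,
\begin{equation}\label{eq:xor}
|\Phi_b(x)|\le\sum_{a\in\Sigma^t}\ \max_{y\in\{\pm1\}^{tn}}|\psi_a(y)|.
\end{equation}
The signs $o_i$ can be absorbed into $b$ without changing its bias.

\subsection{Construction of Kikuchi Matrices}\label{sec:kik}

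Let $\lambda$ be a $2h$-subset of a ground set $U$, with a fixed split into halves $\lambda^1,\lambda^2$. Define a $0/1$ matrix $K_\lambda$, indexed by the $r$-subsets of $U$, by $K_\lambda(S,T)=1$ if and only if $\{S\setminus T,T\setminus S\}=\{\lambda^1,\lambda^2\}$. It is the adjacency matrix of a matching. For $2h\le r\le n/2$, put
\[ \beta=2\binom{n-2h}{r-h}\Big/\binom nr\ \ge\ 2\Bigl(\frac r{8n}\Bigr)^h . \]

\paragraph*{Parities.} If $U=[n]$, the matching covers a $\beta$ fraction of the rows. For $y\in\{\pm1\}^n$ write $y_S=\prod_{j\in S}y_j$, and let $v_y$ be the unit vector proportional to $(y_S)_S$. Then $A=K_\lambda/\beta$ satisfies $\ip{v_y}{Av_y}=y_\lambda$ and $\|Av_y\|^2=1/\beta$.

\paragraph*{Trees.} Now take $U=[n]\times\Sigma$. For $x\in\Sigma^n$ let $X=\{(j,x_j):j\in[n]\}$, and let $v_x$ be the normalized indicator vector of the $r$-subsets of $X$. Put $R=64qn/r$.

\begin{lemma}\label{lem:tree}
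Let $f$ be a $\pm1$-valued tree that reads $2h$ distinct cells on each path. Identify a leaf with the set $\lambda\subseteq U$ of its query--answer pairs, split into the first $h$ and the last $h$. Then $A=\beta^{-1}\sum_\lambda f(\lambda)K_\lambda$ satisfies, for all $x$,
\[ \ip{v_x}{Av_x}=f(x),\qquad \|Av_x\|^2\le R^h,\qquad \|A\|\le R^{2h}. \]
\end{lemma}
\begin{proof}
The first claim holds because $\ip{v_x}{K_\lambda v_x}=\beta\mathbf 1\{\lambda\subseteq X\}$. The third holds because $\|A\|\le q^{2h}/\beta$.

For the second, we show that the vectors $K_\lambda v_x$ have disjoint supports. If $K_\lambda(S,T)=1$ and $T\subseteq X$, then $S\setminus X=\lambda\setminus X$. Two distinct leaves diverge at a cell where they receive different answers. At least one of the two resulting pairs lies outside $X$, and it belongs to only one of the leaves. So $\lambda\setminus X$ determines $\lambda$, and the supports are disjoint.

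Exactly $q^h$ leaves have $\lambda^1\subseteq X$. Exactly $q^h$ have $\lambda^2\subseteq X$: choose the first $h$ answers freely and then follow $x$. A given half lies in at most an $(r/n)^h$ fraction of the $r$-subsets of $X$. Hence $\|Av_x\|^2\le2\beta^{-2}q^h(r/n)^h\le R^h$.
\end{proof}

\section{Pseudorandom Signs and the Trace Method}

Let $p\ge2$ be an even integer. For vector-valued functions of $b$, inner products and norms include an expectation over \emph{uniform} $b$. Write $\xi=E_i\xi+b_i\partial_i\xi$, where neither $E_i\xi$ nor $\partial_i\xi$ depends on $b_i$, and let $\Inf_G(\xi)=\sum_{i\in G}\|\partial_i\xi\|^2$. If $\xi$ has degree at most $p$, then $\Inf_{[m]}(\xi)\le p\|\xi\|^2$. Averaging over some of the signs commutes with fixed matrices and does not increase norms.

Let $Z(b)=\sum_{|\alpha|\le2}b^\alpha Z_\alpha$ be a symmetric matrix. A fixed matrix $\Gamma\succ0$ \emph{dominates} $Z$ if $|\ip\xi{Z\xi}|\le\ip\xi{\Gamma\xi}$ for every $\xi$ of degree at most $p$.

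\begin{lemma}\label{lem:trace}
Suppose that $\Gamma$ dominates $Z$, that the dimension is $N\le2^p$, and that $\cD$ is $(2p,\eta)$-biased. Assume one of the following:
\begin{enumerate}
\item[(i)] $\eta\le(m+1)^{-2p}$;
\item[(ii)] $\Gamma$ is diagonal, the entries in row $\omega$ of all the $Z_\alpha$ have total absolute value at most $\Lambda\Gamma_{\omega\omega}$ for each $\omega$, and $\eta\le\Lambda^{-p}$.
\end{enumerate}
Then $Z(b)\preceq4\Gamma$ except with probability $2^{1-p}$ over $b\sim\cD$.
\end{lemma}
\begin{proof}
Let $B=\Gamma^{-1/2}Z\Gamma^{-1/2}$. Multiplication by $B$, compressed to degree at most $p$, is self-adjoint and has norm at most $1$. Applying it $p/2$ times to a constant vector never exceeds degree $p$. Hence $\E\tr B^p\le N$ for uniform $b$. Also, each coefficient matrix of $B$ has norm at most $1$.

The polynomial $\tr B^p=\tr(\Gamma^{-1}Z)^p$ has degree at most $2p$. The absolute values of its coefficients sum to at most $N(m+1)^{2p}$, and to at most $N\Lambda^p$ in case (ii). So $\E_\cD\tr B^p\le2N$, and Markov's inequality gives $\Pr[\|B\|>4]\le2N4^{-p}$.
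\end{proof}

\begin{lemma}\label{lem:second}
Let $A_i$, $i\in G$, be matrices, and let $D=\sum_iA_i^\top A_i$. If both $D$ and $\sum_iA_iA_i^\top$ have norm at most $\nu$, then every $\xi$ satisfies
\[ \Bigl\|\sum_{i\in G}b_iA_i\xi\Bigr\|^2\le2\ip\xi{D\xi}+4\nu\Inf_G(\xi). \]
\end{lemma}
\begin{proof}
Write $b_i\xi=\partial_i\xi+b_iE_i\xi$. By Cauchy--Schwarz, $\|\sum_iA_i\partial_i\xi\|^2\le\nu\Inf_G(\xi)$. For the other part,
\begin{align*}
\Bigl\|\sum_ib_iA_iE_i\xi\Bigr\|^2&=\sum_i\|A_iE_i\xi\|^2+\sum_{i\ne j}\ip{A_iE_i\partial_j\xi}{A_jE_j\partial_i\xi}\\
&\le\ip\xi{D\xi}+\sum_{i,j}\|A_i\partial_j\xi\|^2\le\ip\xi{D\xi}+\nu\Inf_G(\xi).
\end{align*}
Now use $\|\zeta+\zeta'\|^2\le2\|\zeta\|^2+2\|\zeta'\|^2$.
\end{proof}

For both parts of Theorem~\ref{thm:main} we take
\begin{equation}\label{eq:p}
p=2\lceil r\log(etqn/r)\rceil .
\end{equation}
Then $\binom{tqn}r\le2^{p/2}$ and $10q^t2^{-p}\le n^{-2}$. By taking $c$ large we make $k$ exceed any required constant multiple of $p$.

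\section{Refuting Decision Trees}

This section proves Theorem~\ref{thm:main}(b). The algorithm builds a few pairs $(Z,\Gamma)$ and accepts if $Z(b)\preceq4\Gamma$ for each of them. Case (i) of Lemma~\ref{lem:trace} bounds the probability of rejection.

\subsection{Proof for Even Arity}

Let $A_i$ be the matrix of tree $i$ from Lemma~\ref{lem:tree}. Put $Z=\sum_ib_iA_i$, $D=\sum_iA_i^2$ and $\sigma^2=mR^h$. For $\xi$ of degree at most $p$,
\[ |\ip\xi{Z\xi}|=2\Bigl|\sum_i\ip{\partial_i\xi}{A_iE_i\xi}\Bigr|\le2\sqrt p\,\|\xi\|\,\ip\xi{D\xi}^{1/2}. \]
So $\Gamma=\sqrt p\,(\sigma I+D/\sigma)$ dominates $Z$. If $Z(b)\preceq4\Gamma$, then for all $x$,
\[ \Phi_b(x)=\ip{v_x}{Zv_x}\le4\ip{v_x}{\Gamma v_x}\le8\sqrt{pmR^h}\le2\eps m. \]

\subsection{Proof for Odd Arity}\label{sec:odd}

Our hypotheses give $m\ge n$, so $g=\lceil m/n\rceil\le2m/n$. Sort the outputs by their first query, and cut each class into groups of size at most $g$. This gives at most $2n$ groups $G_u$.

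The next two lemmas concern any symmetric matrices $A_1,\dots,A_m$ and any family of unit \emph{test vectors} $v$ with $|\ip v{A_iv}|\le1$ and $\|A_iv\|^2\le\rho$. Put
\[ M_u=\sum_{i\in G_u}b_iA_i,\qquad D_u=\sum_{i\in G_u}A_i^2,\qquad \sigma^2=g\rho, \]
so that $\ip v{D_uv}\le\sigma^2$.

Fix a threshold $\tau>0$, let $\tau_j=2^j\tau$, and choose $J\ge1$ with $\|D_u\|\le\tau_J$ for all $u$. Let $\Pi_{u0}$ project onto the eigenspaces of $D_u$ with eigenvalue at most $\tau$. For $1\le j\le J$, let $\Pi_{uj}$ project onto those with eigenvalue in $(\tau_{j-1},\tau_j]$, and put $F_{uj}=\Pi_{uj}+2\sum_{l<j}\Pi_{ul}$. For $i\in G_u$ let $\bar A_i=\Pi_{u0}A_i\Pi_{u0}$. The \emph{heavy} and \emph{light} matrices are, respectively,
\[
Z=\sum_u\sum_{j=1}^J\tau_j^{-1}F_{uj}M_u\Pi_{uj}M_uF_{uj},\qquad
Y=\sum_uY_u,\quad Y_u=\sum_{\substack{i,i'\in G_u\\ i\ne i'}}b_ib_{i'}\bar A_i\otimes\bar A_{i'}.
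\]

\begin{lemma}[Heavy part]\label{lem:heavy}
The matrix $\Gamma=8\tau^{-1}\sum_uD_u+16JpI$ dominates $Z$. If $Z(b)\preceq4\Gamma$, then every test vector satisfies
\[ \sum_u\ip v{M_uv}^2\le2\ip{v^{\otimes2}}{Yv^{\otimes2}}+O\bigl(m+n\sigma^4/\tau+Jp\sigma^2\bigr). \]
\end{lemma}
\begin{proof}
Fix $u$ and drop it from the notation. For $j\ge1$, let $A_i'=\tau_j^{-1/2}\Pi_jA_iF_j$. Then
\[ \sum_iA_i'A_i'^\top\preceq4\tau_j^{-1}\Pi_jD\Pi_j\preceq4I,\qquad \sum_iA_i'^\top A_i'\preceq\tau_j^{-1}F_jDF_j . \]
The last matrix is at most $4I$ and at most $4D/\tau_j$. Lemma~\ref{lem:second} therefore gives
\[ \tau_j^{-1}\|\Pi_jMF_j\xi\|^2\le8\tau_j^{-1}\ip\xi{D\xi}+16\Inf_G(\xi). \]
Summing over $j$ and $u$ proves domination.

Put $v_j=\Pi_jv$. Since $M$ is symmetric,
\[ \ip v{Mv}=\ip{v_0}{Mv_0}+\sum_{j\ge1}\ip{v_j}{\Pi_jMF_jv}. \]
We bound the squares of these two terms separately. We have $\sum_{j\ge1}\tau_j\|v_j\|^2\le2\sigma^2$. By Cauchy--Schwarz, the squares of the second term, summed over $u$, are at most
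\[ 2\sigma^2\ip v{Zv}\le8\sigma^2\ip v{\Gamma v}=O(n\sigma^4/\tau+Jp\sigma^2). \]

The square of the first term is $\ip{v^{\otimes2}}{Y_uv^{\otimes2}}+\sum_{i\in G}\ip{v_0}{A_iv_0}^2$. Here
\[ \ip{v_0}{A_iv_0}=\ip v{A_iv}-\ip{v-v_0}{A_i(v+v_0)}. \]
Since $\|v-v_0\|^2\le\sigma^2/\tau$ and $\ip{v+v_0}{D(v+v_0)}\le4\sigma^2$, we get $\sum_{i\in G}\ip{v_0}{A_iv_0}^2\le2|G|+8\sigma^4/\tau$. Summing over $u$ completes the proof.
\end{proof}

\begin{lemma}[Light part]\label{lem:light}
Let $D'=2\sum_uD_u\otimes D_u$ and $\sigma'=2\sigma^2\sqrt n$. Then $\Gamma'=\sqrt p\,(\sigma'I+D'/\sigma')+7\tau pI$ dominates $Y$, and every test vector satisfies $\ip{v^{\otimes2}}{\Gamma'v^{\otimes2}}\le4\sigma^2\sqrt{np}+7\tau p$.
\end{lemma}
\begin{proof}
The matrix $\sum_{i\in G_u}\bar A_i^2$ is at most $\tau I$ and at most $D_u$. For uniform $b$ we have $\E Y_u=0$ and
\[ \E Y_u^2=\sum_{i<i'}(\bar A_i\otimes\bar A_{i'}+\bar A_{i'}\otimes\bar A_i)^2\preceq2D_u\otimes D_u. \]
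Let $\xi$ have degree at most $p$. Write $\xi=\zeta_u+\xi_u$, where $\zeta_u$ is the average of $\xi$ over the signs in $G_u$. Then $\|\xi_u\|^2\le\Inf_{G_u}(\xi_u)=\Inf_{G_u}(\xi)$, and
\[ \ip\xi{Y_u\xi}=2\ip{\xi_u}{Y_u\zeta_u}+\ip{\xi_u}{Y_u\xi_u}. \]
Since $\|Y_u\zeta_u\|^2\le2\ip\xi{(D_u\otimes D_u)\xi}$, the first terms sum to at most $2\sqrt p\,\|\xi\|\ip\xi{D'\xi}^{1/2}$ in absolute value.

For the second term, let $\bar M=\sum_{i\in G_u}b_i\bar A_i$, so that $Y_u=\bar M\otimes\bar M-\sum_i\bar A_i\otimes\bar A_i$. By Lemma~\ref{lem:second}, both $\|(\bar M\otimes I)\xi_u\|^2$ and $\|(I\otimes\bar M)\xi_u\|^2$ are at most $6\tau\Inf_{G_u}(\xi)$. By Cauchy--Schwarz, $\|\sum_i\bar A_i\otimes\bar A_i\|\le\tau$. Thus $|\ip{\xi_u}{Y_u\xi_u}|\le7\tau\Inf_{G_u}(\xi)$, and summing over $u$ proves domination. The last claim follows from $\ip{v^{\otimes2}}{D'v^{\otimes2}}\le\sigma'^2$.
\end{proof}

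\paragraph*{Wrap-up.} For each $a\in\Sigma$, apply both lemmas to the Kikuchi matrices of the subtrees reached after first answer $a$. Call the resulting group sums $M_u^a$. Here $\rho=R^h$, and we choose $\tau=\sigma^2\max\{1,\sqrt{n/p}\}$. Lemma~\ref{lem:tree} allows $J=O(\log R)=O(w\sqrt{n/r})$.

All $2q$ tests pass except with probability $4q2^{-p}\le n^{-2}$. Since $p\ge r$ and $m\le\sigma^2p$, they imply
\[ \sum_u\ip{v_x}{M_u^av_x}^2=O\bigl(m+\sigma^2(\sqrt{np}+Jp)\bigr)=O\bigl(\sigma^2pw\sqrt{n/r}\bigr) \]
for all $a$ and $x$. The contribution of $G_u$ to $\Phi_b(x)$ equals $\ip{v_x}{M_u^av_x}$ for one value of $a$. Therefore
\[ \Phi_b(x)^2\le2n\sum_a\sum_u\ip{v_x}{M_u^av_x}^2=O\bigl(m\,p\,w\sqrt q\,(qn/r)^{t/2}\bigr), \]
which is at most $\eps^2m^2$ under hypothesis (b). All matrices have dimension at most $2^p$, so Theorem~\ref{thm:main}(b) follows.

\paragraph*{Remark: precision.} The two lemmas use only that $D_u\succeq\sum_{i\in G_u}A_i^2$ and $\ip v{D_uv}\le\sigma^2$. After doubling $\sigma^2$, we may replace $D_u$ by a nearby matrix with a rational spectral decomposition, and round the scalar parameters. Each test is then an exact semidefiniteness test over the rationals.

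\section{Refuting Semi-Random XOR Without the Logarithm}

Part (a) rests on the following statement. In this section $p$ is a free parameter.

\begin{proposition}\label{prop:xor}
For every $t\ge2$ there is a constant $c_0$ as follows. Let $e_1,\dots,e_m$ be arbitrary $t$-subsets of $[n]$, let $t\le r\le n/2$, and let $\eps\in(0,\frac12]$. Let $p=\gamma r\log(en/r)$ be an even integer, where $\gamma\ge2$. Suppose that $\cD$ is $(c_0p,\eps^{c_0p})$-biased and that
\[ m\ge c_0\gamma^2\eps^{-6}\,r(n/r)^{t/2}. \]
Then, except with probability $7\cdot2^{-p}$, a deterministic algorithm certifies $\max_y|\sum_ib_iy_{e_i}|\le\eps m$ in time $\mathrm{poly}(m)\eps^{-O(p)}$. For even $t$, the factor $\eps^{-6}$ can be replaced by $\eps^{-4}$.
\end{proposition}

\subsection{Token Graphs}

One lemma will handle both parities. Let $e_1,\dots,e_m\subseteq[n]$ be nonempty sets of size at most $t$. For $\alpha\subseteq[m]$, put $e_\alpha=\bigcup_{i\in\alpha}e_i$ and $y^\alpha=\prod_{i\in\alpha}y_{e_i}$.

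A \emph{token graph} with parameters $(s,H,L,W)$ is a loopless multigraph on a set $\Omega$. Each vertex $\omega$ carries a set $S(\omega)\subseteq[n]$ of at most $s$ tokens. Each edge carries a label $\alpha\subseteq[m]$ of size $1$ or $2$. We require the following.
\begin{enumerate}
\item[(T1)] An edge $\{\omega,\omega'\}$ with label $\alpha$ satisfies $S(\omega)\triangle S(\omega')\subseteq e_\alpha\subseteq S(\omega)\cup S(\omega')$.
\item[(T2)] For each $y\in\{\pm1\}^n$ there are signs $\chi_\omega$ with $\chi_\omega\chi_{\omega'}=y^\alpha$ on every such edge.
\item[(T3)] For each index $i$, each vertex meets at most $H$ edges whose label contains $i$.
\item[(T4)] Each index lies in at most $L/m$ labels, and each label is on at most $W$ edges.
\end{enumerate}
In particular there are at most $L$ labels. Let $\Psi(y)$ be the sum of $b^\alpha y^\alpha$ over all edges.

\begin{lemma}\label{lem:token}
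There is a constant $c_1=c_1(t)$ as follows. Let $\delta\in(0,\frac12]$, $|\Omega|\le2^p$ and $P=s+tp$. Suppose that $\cD$ is $(4P,\delta^{c_1P})$-biased and that
\[ LW/|\Omega|\ge c_1sH\delta^{-4},\qquad m\ge c_1P\delta^{-3}. \]
Then, except with probability $5\cdot2^{-p}$, a deterministic algorithm certifies $\max_y|\Psi(y)|\le\delta LW$. Its running time is polynomial in $m$, the size of the graph, and $\delta^{-P}$.
\end{lemma}

\begin{proof}
Put $\delta_0=\delta/24$, $Q=\lceil\delta_0^{-2}\rceil$ and $d=2LW/|\Omega|$. If $c_1$ is large, the bias $\eta$ is at most $Q^{-P}$ and at most $\delta_0^p$.

We maintain a set of \emph{active} labels, initially all of them. For $V\subseteq[n]$, let $\ind(V)$ be the set of indices that occur in an active label $\alpha$ with $e_\alpha\subseteq V$. A nonempty set $V$ is \emph{dense} if $|\ind(V)|\ge2Q|V|$.

Let $Z(b)$ be the adjacency matrix of the edges with active labels, signed by $b^\alpha$. Let $\Gamma$ be diagonal with $\Gamma_\omega=\deg(\omega)+d$, where degrees count these edges only. Put $B=\Gamma^{-1/2}Z\Gamma^{-1/2}$, and note that $\tr\Gamma\le2d|\Omega|=4LW$.

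\medskip\noindent\emph{Step 1: orienting the lift.} This step adapts the orientation of \cite{SH26a}. The \emph{lift} has states $(\omega,M)$ with $M\subseteq[m]$. An active edge $\{\omega,\omega'\}$ with label $\alpha$ joins $(\omega,M)$ to $(\omega',M\triangle\alpha)$. Let $\widehat Z$ be its adjacency matrix, let $\widehat\Gamma$ be diagonal with entry $\Gamma_\omega$ at $(\omega,M)$, and let $\widehat B=\widehat\Gamma^{-1/2}\widehat Z\widehat\Gamma^{-1/2}$.

Then $\|\widehat B\|\le1$. Also, $\widehat B$ is multiplication by $B(b)$ written in the Fourier basis, so for uniform $b$,
\begin{equation}\label{eq:lift}
\E\tr B^p=\sum_\omega\bigl\|\widehat B^{p/2}\mathbf 1_{(\omega,\emptyset)}\bigr\|^2 .
\end{equation}

The \emph{window} of $(\omega,M)$ is $S(\omega)\cup e_M$. A state is \emph{sparse} if its window contains no dense set. We claim that the restriction of $\widehat B$ to the sparse states has norm at most $\delta_0$. To show this, we assign each lifted edge between sparse states to one of its endpoints. Let the endpoints be $(\omega,M)$ and $(\omega',M')$, with windows $V$ and $V'$, and let the label be $\alpha$.

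Suppose first that $V\ne V'$, say $z\in V\setminus V'$. Either $z\in S(\omega)\setminus S(\omega')$, or $z\in e_i$ for some $i\in M\setminus M'\subseteq\alpha$. In both cases $z\in e_\alpha$, so $z\in S(\omega)$ by (T1). No index $i$ with $z\in e_i$ lies in $M'$. Hence
\[ \{i\in M:z\in e_i\}=\{i\in\alpha:z\in e_i\}\ne\emptyset . \]
So $M$ and the token $z$ determine an index of $\alpha$. Assign the edge to $(\omega,M)$. By (T3), a state receives at most $sH$ edges in this way.

Suppose next that $V=V'$, so that $e_\alpha\subseteq V$ by (T1). Delete the elements of $V$ one at a time, by a rule depending only on $V$, as follows. The current set $V_0$ is not dense, so some $z\in V_0$ lies in $e_i$ for at most $2tQ$ indices $i\in\ind(V_0)$. Call this set of indices $I_z$, and delete $z$. If $z$ is the first element of $e_\alpha$ to be deleted, then $\alpha$ meets $I_z$. Assign the edge to an endpoint that holds $z$ as a token. A state receives at most $2tQsH$ edges in this way.

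Let $H'=(1+2tQ)sH$. Take $\xi$ supported on sparse states, and put $\phi=\widehat\Gamma^{-1/2}\xi$. Applying Cauchy--Schwarz to the assigned and unassigned ends of the edges gives
\[
|\ip\xi{\widehat B\xi}|\le2\Bigl(H'\sum\phi_{\omega,M}^2\Bigr)^{1/2}\Bigl(\sum\deg(\omega)\,\phi_{\omega,M}^2\Bigr)^{1/2}\le2\sqrt{H'/d}\,\|\xi\|^2\le\delta_0\|\xi\|^2 .
\]
This proves the claim.

\medskip\noindent\emph{Step 2: finding a dense set or bounding the trace.} Put $\theta=\delta_0^p/p^2$. For each $\omega$, start from $\mu_0=\mathbf 1_{(\omega,\emptyset)}$. For $0\le j<p/2$, obtain $\mu_{j+1}$ from $\widehat Z\widehat\Gamma^{-1}\mu_j$ by zeroing all entries smaller than $\theta$.

The columns of $\widehat Z\widehat\Gamma^{-1}$ sum to at most $1$. So each $\mu_j$ has total mass at most $1$ and is supported on at most $1/\theta$ states. These states have $|M|\le p$, so their windows have size at most $P$. We search each of these windows exhaustively for a dense subset.

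Suppose that none is found, for any $\omega$. Put $\xi_j=\Gamma_\omega^{1/2}\widehat\Gamma^{-1/2}\mu_j$. Then $\xi_{j+1}$ is a restriction of $\widehat B\xi_j$ to sparse states, so $\|\xi_j\|\le\delta_0^j$ by Step 1. The discarded entries are smaller than $\theta$ and have total mass at most $1$, so $\|\widehat B\xi_j-\xi_{j+1}\|^2\le\theta\Gamma_\omega/d$. Since $\|\widehat B\|\le1$,
\[ \|\widehat B^{p/2}\xi_0\|\le\delta_0^{p/2}+\tfrac p2\sqrt{\theta\Gamma_\omega/d}. \]
By \eqref{eq:lift}, $\E\tr B^p\le3|\Omega|\delta_0^p$ for uniform $b$.

The absolute values of the coefficients of $\tr B^p=\tr(\Gamma^{-1}Z)^p$ sum to at most $|\Omega|$. Hence $\E_\cD\tr B^p\le4|\Omega|\delta_0^p$, and $\|B\|\le4\delta_0$ except with probability $4\cdot2^{-p}$. In that event, (T2) shows that the active labels contribute at most
\begin{equation}\label{eq:active}
\tfrac12|\ip\chi{Z\chi}|\le\tfrac12\|B\|\tr\Gamma\le\delta LW/3
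\end{equation}
to $|\Psi(y)|$.

\medskip\noindent\emph{Step 3: removing dense sets in batches.} We keep an open batch of labels, initially empty, and run Step 2 repeatedly. Suppose it finds a dense set $V$. Greedily choose $Q|V|$ active labels $\alpha$ with $e_\alpha\subseteq V$, each containing an index absent from those chosen before it. This is possible because each label uses at most two indices.

Add these labels to the open batch, and deactivate every label that shares an index with the batch. Once the dense sets used for the batch have total size at least $P$, close it. Then reactivate all labels outside the closed batches, and open a new batch.

After at most $L$ rounds, Step 2 finds nothing and we stop. None of this depends on $b$. The final active labels are handled by \eqref{eq:active}. The open batch has fewer than $2QP$ indices. So at most $2QPL/m\le\delta L/3$ labels are neither active nor in a closed batch, and they contribute at most $\delta LW/3$.

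\medskip\noindent\emph{Step 4: refuting the closed batches.} A closed batch has $L_0\ge QP$ labels and involves at most $2P$ variables. Let $X$ be the maximum over $y$ of the absolute value of its contribution. We compute $X$ by exhaustive search.

Each label of the batch contains an index absent from the earlier ones, so the signs $b^\alpha$ are independent and uniform when $b$ is uniform. Khintchine's inequality, summed over the assignments and corrected for the bias, gives
\[ \E_\cD X^{2P}\le2^{2P}\bigl((2PL_0)^P+\eta L_0^{2P}\bigr)W^{2P}\le\bigl(4L_0W/\sqrt Q\bigr)^{2P}. \]
By Minkowski's inequality, the sum of the values $X$ over all closed batches has $2P$-th moment at most $(4LW/\sqrt Q)^{2P}$. It therefore exceeds $\delta LW/3$ with probability at most $4^{-P}$.

The algorithm accepts if this sum is at most $\delta LW/3$ and $\|B\|\le4\delta_0$. The three contributions then add up to at most $\delta LW$.
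\end{proof}

\subsection{Proof of Proposition~\ref{prop:xor} for Even Arity}

Take $\Omega=\binom{[n]}r$, with each vertex as its own token set. Give the edges of the matching $K_{e_i}$ the label $\{i\}$. This is a token graph with $\chi_S=y_S$ and parameters $(r,1,m,\beta|\Omega|/2)$, and $\Psi(y)=W\sum_ib_iy_{e_i}$.

Apply Lemma~\ref{lem:token} with $\delta=\eps$. It requires $m\beta/2\ge c_1r\eps^{-4}$ and $m\ge c_1P\eps^{-3}$. Since $P=O(\gamma n)$, both follow from $m\ge c_0\gamma^2\eps^{-4}r(n/r)^{t/2}$.

\subsection{Proof of Proposition~\ref{prop:xor} for Odd Arity}

Let $\psi(y)=\sum_ib_iy_{e_i}$. Choose a root in each $e_i$, and form groups $G_u$ with a common root as in Section~\ref{sec:odd}. From now on, $e_i$ denotes the $2h$-set left after deleting the root.

Take $A_i=K_{e_i}/\beta$, with test vectors $v_y$ and $\rho=1/\beta$. The matrix $D_u$ is diagonal with entries $d_u(S)/\beta^2$, where $d_u(S)$ counts the matchings from $G_u$ that cover $S$. Choose $\tau=H_0/\beta^2$, where $H_0=\lceil c_2\eps^{-2}\rceil$ and $c_2$ is a large constant.

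\paragraph*{The heavy part.} We check condition (ii) of Lemma~\ref{lem:trace} for the pair in Lemma~\ref{lem:heavy}. A term in row $T$ of $Z$ comes from a path $T\to S\to T'$ within one group $u$, with $S$ in the range of some $\Pi_{uj}$. It has absolute value at most $4/(\beta^2\tau_j)$, and there are $d_u(S)\le\beta^2\tau_j$ choices for the second step. The row total is thus at most $4\sum_ud_u(T)\le H_0\Gamma_{TT}$, so we may take $\Lambda=H_0$.

Except with probability $2^{1-p}$, Cauchy--Schwarz over the groups and Lemma~\ref{lem:heavy} now certify
\begin{equation}\label{eq:oddxor}
\psi(y)^2\le4n\ip{v_y^{\otimes2}}{Yv_y^{\otimes2}}+O\bigl(nm+m^2/H_0+Jpm/\beta\bigr).
\end{equation}
Put $\mu=\eps^2m/r$. Since $\|D_u\|/\tau\le g/H_0\le\mu$, we may take $J=O(\log\mu)$. Then
\[ \frac{Jpm/\beta}{\eps^2m^2}=O\Bigl(\frac{\log\mu}{\mu}\cdot\gamma\,(n/r)^h\log(en/r)\Bigr). \]
As $\mu\ge c_0\gamma^2(n/r)^{h+1/2}$, this ratio is arbitrarily small when $c_0$ is large. So for large $c_2$ and $c_0$, the error term in \eqref{eq:oddxor} is at most $\eps^2m^2/2$.

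\paragraph*{The light part.} For $i\in G_u$, the matrix $\beta\bar A_i$ is the matching $K_{e_i}$ restricted to the sets $S$ with $d_u(S)\le H_0$. Hence $\beta^2Y$ is the signed adjacency matrix of a multigraph on $\Omega=\binom{[n]}r\times\binom{[n]}r$, whose labels are pairs $\{i,i'\}$ from a common group.

Give $(S,S')$ the tokens $S\cup S'$ and the sign $y_Sy_{S'}$. Then (T1) and (T2) hold. For (T3), an edge whose label contains $i$ applies $i$ in one of the two coordinates, and there are at most $H_0$ choices of $i'$ in the other. We obtain a token graph with parameters $(2r,2H_0,mg,\beta^2|\Omega|)$, and $\ip{v_y^{\otimes2}}{Yv_y^{\otimes2}}=2\Psi(y)/W$.

Apply Lemma~\ref{lem:token} with $\delta=\eps^2/32$. Its first condition holds because $LW/|\Omega|\ge m^2\beta^2/n=\Omega(c_0^2r\eps^{-12})$, while $sH\delta^{-4}=O(r\eps^{-10})$. Its second holds because $P\delta^{-3}=O(\gamma n\eps^{-6})$. The first term of \eqref{eq:oddxor} is then at most $8n\delta mg\le\eps^2m^2/2$. This proves Proposition~\ref{prop:xor}.

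\subsection{Proof of Theorem~\ref{thm:main}(a)}

Apply Proposition~\ref{prop:xor} to each of the $q^t$ instances in \eqref{eq:xor}, with $tn$ variables, accuracy $\eps/q^t$, and $p$ as in \eqref{eq:p}. Here $\gamma=O(w)$, so it suffices to have $O(w^2q^{6t}\eps^{-6}r(n/r)^{t/2})$ outputs. Hypothesis (a) provides these, as well as the required bias. Except with probability $7q^t2^{-p}\le n^{-2}$, we certify $|\Phi_b(x)|\le\eps m$ for all $x$. \qed

\section{Bounds for the Cell-Probe Model}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
We may assume $S\le m$. As in \cite{KPI25,GLY25}, the query algorithm is a $t$-query circuit on $\Sigma^S$ whose range contains every row of $f$. Put $r=\lfloor k/(3c\log m)\rfloor$, with $c$ from Theorem~\ref{thm:main}. Then $r\ge t$ and $\lceil cr\log(qS/r)\rceil\le k$.

The projection of the distribution onto $k$ coordinates has collision probability at most $2^{-k}+\eta^2\le2^{1-k}$. Hence $Sw\ge k-1$, which gives $r\le S/2$.

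The conclusion of Theorem~\ref{thm:main} fails for $\eps=\frac14$, so the relevant hypothesis on $m$ must fail too. Part (b) gives $m=O(\kappa k(qS/r)^{t/2})$, and part (a) gives $m=O(q^{7t}r(S/r)^{t/2})$. Solving for $S$ yields the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
We use the standard first-moment argument for sparse linear systems. Identify $\Sigma$ with $\mathbb F_2^w$, and form $t$ tables of $n_0=\lfloor n/t\rfloor\ge kq$ cells each. Each output independently chooses a random cell and a random nonzero mask in every table. It returns the parity of the $t$ inner products of the masks with the cells. The outputs are $k$-wise independent unless, for some nonempty set of at most $k$ outputs, the masks cancel in every cell.

Fix $s\le k$ outputs and one table. Cancellation requires the probes to hit $j\le s/2$ distinct cells, each at least twice. The masks in each such cell then cancel with probability at most $1/(q-1)$. Since $s(q-1)\le n_0$, the total probability is at most
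\[
\sum_{j\le s/2}\binom{n_0}j\Bigl(\frac j{n_0}\Bigr)^s(q-1)^{-j}\le\sum_{j\le s/2}e^j\Bigl(\frac s{n_0(q-1)}\Bigr)^{s/2}\le\Bigl(\frac{11s}{n_0q}\Bigr)^{s/2}.
\]
The tables are independent, so the construction fails with probability at most
\[ \sum_{s=2}^k\Bigl[\frac{em_0}s\Bigl(\frac{11s}{n_0q}\Bigr)^{t/2}\Bigr]^s . \]
This is less than $1$ when $m_0$ is a small enough constant times $k(qn/k)^{t/2}$.

For the second claim, repeat each output $N$ times, where $N$ is the largest odd integer not exceeding $\max\{1,1/(8\eps^2)\}$. Draw $x$ uniformly. Then draw each block of $b$ uniformly among the strings whose majority equals the corresponding output. Any $k$ blocks are jointly uniform, so $b$ is $k$-wise independent. Its expected correlation with $C(x)$ is $1$ if $N=1$, and at least $1/\sqrt{2N}\ge2\eps$ otherwise.
\end{proof}

\section{Algorithm for Range Avoidance}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
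We follow the reduction of \cite{GLY25}, using Theorem~\ref{thm:main}(a) as the refutation step. We may assume $n>2^t$, since otherwise exhaustive search suffices. If more than $n$ outputs are affine over $\mathbb F_2$, Gaussian elimination finds a string outside the range. Otherwise discard the affine outputs, and let $m$ count the rest.

Each remaining output is a function $g_i$ of $t$ distinct inputs, with $|\widehat g_i([t])|\le1-2^{1-t}$. For $\alpha\subsetneq[t]$, the coefficient $\widehat g_i(\alpha)$ is the average over $z\in\{\pm1\}^t$ of the signs $g_i(z)z_\alpha$. So the vector formed by the $\alpha$-terms of all outputs is an average of $2^t$ circuits, each making $t-1$ queries.

Apply Theorem~\ref{thm:main}(a) to all of these circuits, with depth $t-1$, $q=2$, $r=t$ and $\eps=4^{-t}$. If they are all certified for $b$, then for every $x$,
\[ \Phi_b(x)\le(1-2^{1-t})m+(2^t-1)\cdot2\cdot4^{-t}m<m, \]
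so $b$ lies outside the range. This happens with probability at least $1-4^tn^{-2}>0$.

Here $k=O(\log n)$ and $\eta=n^{-O(1)}$, so there is an explicit $(k,\eta)$-biased sample space of polynomial size \cite{NN93}. We try each of its points in turn.
\end{proof}

\end{document}
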